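\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\tO}{\widetilde O}
\newcommand{\tOm}{\widetilde\Omega}
\newcommand{\tTh}{\widetilde\Theta}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\title{The non-adaptive query complexity of unateness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $\tTh(n^{3/4})$ non-adaptive queries are necessary and sufficient to test, with two-sided error, whether $f:\zo^n\to\zo$ is unate or far from unate. The earlier bounds were $\tOm(n^{2/3})$ and $\tO(n)$. Our bounds are also tight in the proximity parameter and in the size of the range. Both build on the work of Buhrman, Garc\'ia-Soriano, Matsliah and de Wolf~\cite{bgmw} on $k$-parities: the tester identifies variables from random subsets fixed in advance, and the lower bound turns a tester into a one-way protocol that is analyzed as a random-access code.
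\end{abstract}

\section{Introduction}

A function $f:\zo^n\to\{0,1,\dots,R\}$ is \emph{unate} if, in each variable separately, it is non-decreasing or non-increasing. Equivalently, it becomes monotone after some of its variables are negated. The case of most interest is $R=1$, where $f$ is Boolean. An \emph{$i$-edge} is a pair of inputs that differ only in variable~$i$. It has \emph{sign}~$+$ if $f$ increases when that variable goes from 0 to~1, sign~$-$ if $f$ decreases, and no sign otherwise. So $f$ is unate exactly when no variable has edges of both signs. Our subject is this question:
\begin{quote}
An algorithm must fix all its queries to $f$ before it sees any answer. How many queries does it need in order to accept if $f$ is unate, and reject if $f$ is $\eps$-far from unate, in each case with probability at least $2/3$?
\end{quote}
The function $f$ is \emph{$\eps$-far} from unate if every unate function differs from it on at least an $\eps$ fraction of the inputs. It does not matter whether that function may take real values, since rounding and truncating preserve unateness. A tester has \emph{one-sided error} if it never rejects a unate function. The notation $\tO,\tOm,\tTh$ hides factors polylogarithmic in $n/\eps$. Logarithms are in base~2, and $n$ is assumed to be sufficiently large.

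The problem was introduced by Goldreich et al.~\cite{gglrs}, who gave a non-adaptive tester with $O(n^{3/2}/\eps)$ queries. Khot and Shinkar~\cite{ks} reached $\tO(n/\eps)$ adaptively. Baleshzar et al.~\cite{bcprs} achieved $O(\frac n\eps\log\frac n\eps)$ non-adaptively for any range, and showed that this is optimal for real-valued functions and constant~$\eps$.

For Boolean functions and constant $\eps$, Chen, Waingarten and Xie~\cite{cwxa} proved that every tester needs $\tOm(n^{2/3})$ queries. They and Baleshzar et al.~\cite{bcprs2} also proved that non-adaptive testers with one-sided error need $\tOm(n)$. Adaptive testers with one-sided error were then found that make $\tO(n^{3/4}/\eps^2)$ queries~\cite{cwxb} and finally $\tO(n^{2/3}/\eps^2)$ queries~\cite{cw}. This settled three of the four standard models. For the fourth, non-adaptive testing with two-sided error, the best bounds we know of were $\tOm(n^{2/3})$ and $\tO(n)$. We show that neither is the answer:
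\begin{center}
\begin{tabular}{l|cc}
 & one-sided error & two-sided error\\ \hline
adaptive & $\tTh(n^{2/3})$ & $\tTh(n^{2/3})$\\
non-adaptive & $\tTh(n)$ & $\tTh(n^{3/4})$ (this paper)
\end{tabular}
\end{center}
Thus adaptivity saves a polynomial factor even when two-sided error is allowed, and two-sided error saves a polynomial factor when adaptivity is not.

More generally, there is a constant $\eps_0>0$ such that for all $R\ge1$ and $2^{-n/3}\le\eps\le\eps_0$ the non-adaptive query complexity is $\tTh(q^*)$, where
\begin{equation}\label{eq:main}
q^*=\min\left\{\frac{\sqrt R\,n^{3/4}}{\eps^{3/2}},\ \frac n\eps\right\}.
\end{equation}
The tester is in Section~\ref{sec:upper} and the matching lower bound is in Section~\ref{sec:lower}.

\paragraph{History and related work.}
Our starting point is the $\Theta(k\log k)$ bound for non-adaptively testing $k$-parities in~\cite{bgmw}. That tester finds the influential variables without binary search. It queries random subsets and, for each variable, tallies the answers on the subsets containing it. We use a signed tally, which shows that an edge of a given sign exists without ever querying that edge. The rest of our tester follows the plan of the adaptive tester in~\cite{cwxb}: work with many variables at once, orient each variable according to a score, and wait for a collision. The edge search in~\cite{cwxb} also uses random subsets, but confirms its candidate with an adaptive query. Stability under noise and the isoperimetric inequality we need go back to Khot, Minzer and Safra~\cite{kms}.

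The lower bound of~\cite{bgmw} refines the communication method of Blais, Brody and Matulef~\cite{bbm}. A non-adaptive tester gives a \emph{one-way} protocol, and Alice's message is then bounded as a random-access code~\cite{nayak}. We do the same, with two changes. Bob's input describes only the parts of the function that the queries touch. Also, Alice is charged for the information in her message, as in~\cite{cswy}, and not for its length. At one bit per query our reduction would give only $\Omega(\sqrt n)$.

The hard functions are variants of those in~\cite{cwxa}. These are built from Talagrand's random DNFs~\cite{talagrand}, which Belovs and Blais~\cite{bb} first used against adaptive testers. Stacking several bands to exploit a larger range appears in~\cite{bkr}.

\section{Upper bounds}\label{sec:upper}

If $\eps<R/\sqrt n$ then $q^*=n/\eps$, and the non-adaptive $O(\frac n\eps\log\frac n\eps)$-query tester of~\cite{bcprs} suffices. So in this section we assume $\eps\ge R/\sqrt n$, and in particular $R\le\sqrt n$.

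We use two known inequalities. The first is Hoeffding's: the average of $T$ i.i.d.\ $\pm1$-valued random variables is within $\eta$ of its expectation, except with probability
\begin{equation}\label{eq:hoeffding}
2\exp(-\eta^2T/2).
\end{equation}
The second is the robust directed Talagrand inequality. It was proved for Boolean functions, up to a logarithmic factor, in~\cite{kms}, sharpened in~\cite{prw}, and extended to real-valued functions in~\cite{bkr}.

\begin{theorem}[\cite{kms,prw,bkr}]\label{thm:kms}
There is a constant $c_0>0$ with the following property. Let $f:\zo^n\to\mathbb R$ be $\eps$-far from monotone. Assign each edge of sign~$-$ to one of its two endpoints in any way, and let $\deg(x)$ be the number of edges assigned to~$x$. Then $\E_x\sqrt{\deg(x)}\ge c_0\eps$.
\end{theorem}

For $x\in\zo^n$ and $S\subseteq[n]$, let $K(x,S)$ be the subcube of inputs that agree with $x$ outside~$S$. For $i\in S$ and a sign $\sigma$, call this subcube \emph{$(i,\sigma)$-clean} if $f$ agrees on at least $95\%$ of it with a function $g(y_i)$ such that $g(1)-g(0)$ is nonzero and has sign~$\sigma$. Two such functions with different pairs $(i,\sigma)$ disagree on at least half of the subcube. Hence a subcube is clean for at most one pair.

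\begin{claim}\label{clm:sign}{\bf Sign test\ }
Given a subcube $K=K(x,S)$, one can make $O(\log n)$ non-adaptive queries and output a list of pairs such that, with probability at least $1-n^{-8}$:
\begin{itemize}
\item if $(i,\sigma)$ is listed, then $f$ has an $i$-edge of sign $\sigma$;
\item if $K$ is $(i,\sigma)$-clean, then $(i,\sigma)$ is listed.
\end{itemize}
\end{claim}
\begin{proof}
For $v\in[R]$, let $F_v(y)=1$ if $f(y)\ge v$ and $F_v(y)=-1$ otherwise. For $i\in S$ put
$$c_{i,v}=\E_{y\in K}\big[F_v(y)(2y_i-1)\big].$$
Query $\lceil2000\ln n\rceil$ uniformly random points of $K$, and use this one sample to estimate all the $c_{i,v}$. By~\eqref{eq:hoeffding} and a union bound, all estimates $\tilde c_{i,v}$ are within $1/10$ of the truth with probability at least $1-n^{-8}$. List $(i,\sigma)$ if $\sigma\tilde c_{i,v}\ge1/2$ for some~$v$.

The number $c_{i,v}$ is half the average increase of $F_v$ along the $i$-edges of $K$. So if $\sigma c_{i,v}>0$, one of these edges has sign $\sigma$. This gives the first item. If $K$ is $(i,\sigma)$-clean with function~$g$, take $v=\max\{g(0),g(1)\}$. Then $F_v(y)=\sigma(2y_i-1)$ on $95\%$ of $K$, so $\sigma c_{i,v}\ge9/10$. This gives the second.
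\end{proof}

Let $\Inf(f)=\sum_i\Pr_x[f(x)\ne f(x\oplus e_i)]$. If $f$ is unate then so is each $F_v$, and Parseval's identity gives
$$\Inf(f)\le\sum_{v}\Inf(F_v)=\sum_v\sum_i\big|\E_x[F_v(x)(2x_i-1)]\big|\le R\sqrt n.$$
The tester includes an \emph{influence check}. It samples $O(\sqrt n/R)$ random edges and distinguishes $\Inf(f)\le R\sqrt n$ from $\Inf(f)>4R\sqrt n$ with error at most $1/100$, rejecting in the second case. In the next two subsections we may therefore assume that $f$ is $\eps$-far from unate and that $\Inf(f)\le4R\sqrt n$.

\subsection{Stable edges of both signs}

Set
$$p_0=\frac{\eps}{R\sqrt n}\ge\frac1n,\qquad L=\lceil\log(1000n)\rceil,$$
and call the $L$ numbers $p_0,p_0/2,\dots,p_0/2^{L-1}$ \emph{levels}. A \emph{$p$-neighbor} of $x$ is obtained by putting each variable in $S$ independently with probability $p$ and then drawing a uniform point of $K(x,S)$. Equivalently, each bit of $x$ is flipped with probability $p/2$. Say that $x$ is \emph{$p$-stable} if a $p$-neighbor $y$ has $f(y)\ne f(x)$ with probability at most $1/1000$.

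The lowest level is at most $1/(500n)$, so every point is stable at that level. Let the level of $x$ be the largest level $p$ such that $x$ is stable at $p$ and at all lower levels. The level of an edge is the smaller of the levels of its endpoints.

If $x$ is uniform and $y$ is a $p$-neighbor, then flipping the bits one at a time shows that $\Pr[f(x)\ne f(y)]\le\frac p2\Inf(f)\le2\eps p/p_0$. A point of level $p<p_0$ is not $2p$-stable, so Markov's inequality gives
\begin{equation}\label{eq:few}
\Pr_x[x\text{ has level }p]\le4000\,\eps\,p/p_0\qquad(p<p_0).
\end{equation}

Let $\beta^\sigma_{i,p}$ be the fraction of $i$-edges that have sign $\sigma$ and level $p$. Define
$$\lambda_i^\sigma=\frac1L\sum_p\frac p{p_0}\,\beta_{i,p}^\sigma,\qquad\lambda_i=\min\{\lambda_i^+,\lambda_i^-\}\le1.$$

\begin{lemma}\label{lem:weight}
$\sum_i\lambda_i\ge\Lambda$, where $\Lambda=c_1\eps/L^2$ and $c_1>0$ is an absolute constant.
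\end{lemma}
\begin{proof}
Negating variable $i$ exchanges $\lambda_i^+$ and $\lambda_i^-$ and preserves the distance to unateness. So we may assume $\lambda_i=\lambda_i^-$ for all~$i$. The function is then still $\eps$-far from monotone.

Assign each edge of sign $-$ to an endpoint of smaller level, breaking ties arbitrarily. Let $E_p=\frac12\sum_i\beta^-_{i,p}$. This is $2^{-n}$ times the sum of $\deg(x)$ over the points of level~$p$. Put
$$W=\sum_p\frac p{p_0}E_p=\frac L2\sum_i\lambda_i.$$
At level $p_0$ we use $\sqrt{\deg(x)}\le\deg(x)$. At each other level we use Cauchy--Schwarz and~\eqref{eq:few}. Theorem~\ref{thm:kms} and one more application of Cauchy--Schwarz give
$$c_0\eps\le E_{p_0}+\sum_{p<p_0}\sqrt{4000\,\eps\,(p/p_0)E_p}\le W+\sqrt{4000\,\eps LW}.$$
Hence $W=\Omega(\eps/L)$, and the lemma follows.
\end{proof}

\subsection{Testing one random set of variables}

A \emph{trial of length $t$} is the following procedure.
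\begin{itemize}
\item Form $U\subseteq[n]$ by including each variable independently with probability $p_0$.
\item Perform a number of independent \emph{probes}. This number is drawn from the Poisson distribution with mean~$t$.
\item In each probe, pick a uniformly random level $p$ and a uniformly random $x\in\zo^n$. Form $S\subseteq U$ by keeping each element independently with probability $p/p_0$. Run the sign test on $K(x,S)$.
\end{itemize}
The trial has a \emph{collision} if, for some $i$, one probe has an $(i,+)$-clean subcube and another has an $(i,-)$-clean subcube.

Given $U$, let $\alpha_i^\sigma$ be the probability that the subcube of a probe is $(i,\sigma)$-clean. Call $i$ \emph{good} if $i\in U$ and $\alpha_i^\sigma\ge\lambda_i^\sigma/2$ for both signs.

\begin{claim}\label{clm:good}
For every $i$ we have $\Pr_U[i\text{ is good}\mid i\in U]\ge4/5$.
\end{claim}
\begin{proof}
Fix $\sigma$. Call a probe \emph{promising} if $i\in S$ and the $i$-edge through $x$ has sign $\sigma$ and level exactly~$p$. For every $U$ containing $i$, a probe is promising with probability $\lambda_i^\sigma$.

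Now let $U$ be random subject to $i\in U$. Condition on the probe being promising, and on $p$ and~$x$. The variables other than $i$ then belong to $S$ independently with probability~$p$. Let $x^0,x^1$ be the endpoints of the edge, and let $g(a)=f(x^a)$.

A uniform $y\in K(x,S)$ with $y_i=a$ is distributed as a $p$-neighbor of $x^a$, conditioned on bit $i$ not being flipped. That condition has probability at least $1/2$, and $x^a$ is $p$-stable. So $\Pr_{S,y}[f(y)\ne g(y_i)]\le2/1000$. By Markov's inequality, the subcube fails to be $(i,\sigma)$-clean with probability at most $1/25$.

Thus the probability that a probe is promising but not $(i,\sigma)$-clean is at most $\lambda_i^\sigma/25$ on average over~$U$. It exceeds $\lambda_i^\sigma/2$ with probability at most $2/25$. A union bound over the two signs finishes the proof.
\end{proof}

\begin{claim}\label{clm:trial}
Let $\mu_t=p_0\sum_i\min\{1,t\lambda_i\}^2$. A trial of length $t$ has a collision with probability at least $\min\{1,\mu_t\}/20$.
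\end{claim}
\begin{proof}
Write $z_i=\min\{1,t\lambda_i\}^2$. Let $X=\sum_{i\in U}z_i$, and let $Y\le X$ be the same sum over the good~$i$. Then $\E X=\mu_t$ and $\E X^2\le\mu_t+\mu_t^2$. By Claim~\ref{clm:good}, $\E Y\ge\frac45\mu_t$.

Fix $U$. Each subcube is clean for at most one pair, so the numbers of $(i,\sigma)$-clean probes, over all pairs, are independent Poisson variables with means $t\alpha_i^\sigma$. A good $i$ gives a collision with probability at least $(1-e^{-t\lambda_i/2})^2\ge z_i/9$. Hence there is a collision with probability at least $1-e^{-Y/9}\ge Y/(9+Y)$.

We may assume $\mu_t>0$. Averaging over $U$ and using Cauchy--Schwarz,
$$\E\Big[\frac Y{9+Y}\Big]\ge\frac{(\E Y)^2}{\E[Y(9+Y)]}\ge\frac{16}{25}\cdot\frac{\mu_t}{10+\mu_t}\ge\frac{\min\{1,\mu_t\}}{20}.$$
\end{proof}

\subsection{Choosing the length of the trials}

A few long trials work best when the weight $\sum_i\lambda_i$ is spread over many variables. Many short trials work best when it is concentrated. The tester covers both cases by trying every scale. Let $Q$ be the smallest power of two that is at least $8L\sqrt{n/p_0}/\Lambda$. Then
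$$Q=O\big(\sqrt R\,n^{3/4}\eps^{-3/2}\log^3n\big),$$
so $Q=O(n^{3/2}\log^3n)$ and $\log Q\le2L$.

\begin{lemma}\label{lem:scale}
If $\sum_i\lambda_i\ge\Lambda$, then some $t\in\{1,2,4,\dots,Q\}$ satisfies $(Q/t)\min\{1,\mu_t\}\ge1$.
\end{lemma}
\begin{proof}
Suppose first that the variables with $\lambda_i\le1/Q$ have total weight at least $\Lambda/2$. By Cauchy--Schwarz, $\mu_Q\ge p_0Q^2\Lambda^2/(4n)\ge1$, so $t=Q$ works.

Otherwise, for some $t\in\{2,4,\dots,Q\}$, the variables with $1/t<\lambda_i\le2/t$ have total weight at least $\Lambda/(2\log Q)$. There are then at least $t\Lambda/(4\log Q)$ of them, and each contributes $p_0$ to $\mu_t$. Since $np_0\ge1$,
$$\frac Qt\,\mu_t\ge\frac{Qp_0\Lambda}{4\log Q}\ge\frac{2L\sqrt{np_0}}{\log Q}\ge1.$$
We also have $Q/t\ge1$, so this $t$ works.
\end{proof}

The full tester runs the influence check and, for each $t\in\{1,2,4,\dots,Q\}$, runs $100Q/t$ independent trials of length~$t$. It rejects if the influence check rejects, or if the sign tests list both $(i,+)$ and $(i,-)$ for some~$i$. No choice depends on an answer.

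The expected number of probes is $100Q(\log Q+1)$. If the number drawn exceeds 100 times this, which has probability at most $1/100$, the tester accepts without querying. So it makes $O(Q\log^2n)$ queries and runs at most $n^2$ sign tests. With probability $1-o(1)$, all of these satisfy both items of Claim~\ref{clm:sign}.

A unate function is therefore rejected with probability at most $1/100+o(1)$. Now let $f$ be $\eps$-far from unate. If $\Inf(f)>4R\sqrt n$, the influence check rejects with probability at least $99/100$. If not, Lemmas~\ref{lem:weight} and~\ref{lem:scale} and Claim~\ref{clm:trial} show that some trial has a collision with probability at least $1-e^{-5}$. In both cases $f$ is rejected with probability more than $2/3$. This proves:

\begin{theorem}\label{thm:upper}
For $\eps\ge R/\sqrt n$, unateness of $f:\zo^n\to\{0,\dots,R\}$ can be tested with two-sided error using $O(\sqrt R\,n^{3/4}\eps^{-3/2}\log^5n)$ non-adaptive queries.
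\end{theorem}

\section{Lower bounds}\label{sec:lower}

\subsection{The one-way complexity of sampled equality}

The \emph{sampled equality} problem has parameters $m$ and $k$. Alice receives a uniformly random $r\in\zo^m$. A second string $r'$ is either equal to $r$ or an independent uniformly random string. Bob receives independent uniform indices $j_1,\dots,j_k\in[m]$ together with the bits $r'_{j_1},\dots,r'_{j_k}$. Alice does not see the indices. She sends one message $M$, which may depend on private coins, and Bob accepts or rejects. The \emph{advantage} of the protocol is the difference between his acceptance probabilities in the two cases.

For $k\le m$, Alice obtains a constant advantage by sending the first $\lceil m/k\rceil$ bits of $r$. The entropy argument behind the random-access code bound~\cite{nayak} shows that she cannot do much better, even if we count only the mutual information $I(r;M)$, measured in bits.

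\begin{theorem}\label{thm:oneway}
Every one-way protocol for sampled equality has advantage at most $\sqrt{k\,I(r;M)/m}$.
\end{theorem}
\begin{proof}
Let $J=\{j_1,\dots,j_k\}$, and fix the indices. If $r'=r$, Bob sees $(M,r_J)$. Otherwise he sees a pair with the same marginals whose two parts are independent. The relative entropy between these two views is $I(M;r_J)$.

The bits of $r$ are independent, so conditioning on more of them can only increase the information about a given bit. By the chain rule,
$$I(M;r_J)\le\sum_{j\in J}I(M;r_j\mid r_1,\dots,r_{j-1}).$$
Each $j$ lies in $J$ with probability at most $k/m$, and the sum over all $j\in[m]$ equals $I(M;r)$. So the average relative entropy is at most $k\,I(r;M)/m$. Pinsker's inequality and concavity of the square root give the result.
\end{proof}

The next claim is what makes Alice's message cheap in the reduction.

\begin{claim}\label{clm:cheap}
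Let $P\subseteq\zo^m$ be a nonempty set known to both players, and let $A$ be the set of coordinates on which its strings do not all agree. Suppose Alice privately picks a uniform $j\in[m]$. She can tell Bob the bits $a_j\oplus r_j$, for all $a\in P$, using a message $M$ with $I(r;M)\le(|A|+1)/m$.
\end{claim}
\begin{proof}
If $j\in A$, she sends $j$ and $r_j$. If $j\notin A$, all the required bits are equal. She sends their common value and does not reveal~$j$.

Which case occurs is independent of $r$. The first has probability $|A|/m$ and reveals one bit of information. The second has probability $m'/m$, where $m'=m-|A|$. In that case, given $r$, the bit she sends is 1 with probability $(1+\delta)/2$, where $\delta$ is an average of $m'$ independent uniform signs determined by~$r$. The binary entropy function satisfies $H(\frac{1+\delta}2)\ge1-\delta^2$, so this bit reveals at most $\E\delta^2=1/m'$ bits of information. The total is at most $|A|/m+1/m$.
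\end{proof}

\subsection{Functions made of small cells}

Let $n=2m$; for odd $n$, add a dummy variable. In this subsection assume $n^{-1/2}\le\eps\le\eps_0$. For a large constant $\kappa$, put
$$s=\lceil\kappa\eps\sqrt m\,\rceil,\qquad h=\min\{R,s\},\qquad b=\lceil s/h\rceil,$$
and take $\eps_0=1/(4\kappa)$. Then $s\le hb\le2s\le\sqrt m$.

Starting at Hamming weight $\lceil m/2\rceil$ and moving up, cut $h$ consecutive \emph{bands} $B_1,\dots,B_h$ out of $\zo^m$, each consisting of $b$ weights. Let $B$ be their union, and let $\nu$ denote the uniform measure. Each of these $hb$ weights has measure $\Theta(1/\sqrt m)$. So we can fix $\kappa$ such that
\begin{equation}\label{eq:band}
720\,\eps\le\nu(B)=O(\eps).
\end{equation}

Let $w=\lfloor m/(4b)\rfloor$, so that $w\ge m/(8b)\ge\sqrt m/8$. We identify strings with subsets of $[m]$. A fixed string of weight $t$ contains a random $w$-subset with probability $\pi(t)=\binom tw/\binom mw$. Let $t_g$ be the largest weight in $B_g$. For each band $B_g$, draw $N_g=\lfloor1/\pi(t_g)\rfloor$ independent uniform $w$-subsets of $[m]$, called its \emph{terms}. The \emph{cell} of a term consists of the strings in its band that contain this term and no other term of that band. Cells are disjoint, and each has measure at most $2^{-w}$.

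\begin{claim}\label{clm:cells}
Over the choice of the terms:
\begin{itemize}
\item each $u\in B$ lies in a cell with probability at least $1/15$;
\item two strings at Hamming distance $d$ lie in the same cell with probability at most $e^{-d/(16b)}$.
\end{itemize}
\end{claim}
\begin{proof}
For $t\ge m/2$ we have $\pi(t+1)/\pi(t)=1+w/(t+1-w)\le1+1/b$. So every $u\in B_g$ satisfies $\pi(t_g)/e\le\pi(|u|)\le\pi(t_g)$. It lies in a cell with probability
$$N_g\,\pi(|u|)\,(1-\pi(|u|))^{N_g-1}\ge\frac1{2e}\cdot\frac1e\ge\frac1{15}.$$
For the second item we may assume that both strings $u,v$ are in the same band $B_g$. Then $|u\cap v|\le t_g-d/2$. They contain a common term with probability at most
$$N_g\,\pi(|u\cap v|)\le\frac{\pi(|u\cap v|)}{\pi(t_g)}\le\Big(1-\frac d{2m}\Big)^w\le e^{-d/(16b)}.$$
\end{proof}

Let $\gamma$ be the total measure of the cells. We have $\gamma\le\nu(B)$ and $\E\gamma\ge\nu(B)/15$, so $\gamma\ge\nu(B)/30$ with probability at least $1/30$. From now on the terms are drawn conditioned on this event. By~\eqref{eq:band} we then have $\gamma\ge24\eps$, and the bound in the second item of Claim~\ref{clm:cells} grows by a factor of at most 30.

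Give each cell $c$ an independent uniform \emph{owner}, Alice or Bob, and an independent uniform \emph{direction} $j_c\in[m]$. Given $r,r'\in\zo^m$, let $\xi_c=r_{j_c}$ if Alice owns $c$, and $\xi_c=r'_{j_c}$ if Bob does. For $u,a\in\zo^m$ define
$$
F(u,a)=\begin{cases}
0&\text{if the weight of $u$ is below all bands},\\
h&\text{if the weight of $u$ is above all bands},\\
g-1&\text{if $u\in B_g$ contains no term of $B_g$},\\
g&\text{if $u\in B_g$ contains at least two terms of $B_g$},\\
g-1+(a_{j_c}\oplus\xi_c)&\text{if $u\in B_g$ lies in the cell $c$}.
\end{cases}
$$
Finally, pick a uniform $m$-subset $C\subseteq[n]$ and a uniform $z\in\zo^m$, and let
$$f(x)=F(x_C\oplus z,\ x_{[n]\setminus C}).$$
We say that $x$ lies in $B$, or in a cell, if $x_C\oplus z$ does.

\begin{lemma}\label{lem:far}
If $r'=r$, then $f$ is unate. If $r$ and $r'$ are independent and uniform, then $f$ is $\eps$-far from unate with probability $1-o(1)$.
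\end{lemma}
\begin{proof}
It suffices to consider $F$. Its values on $B_g$ lie in $\{g-1,g\}$, and within a band, increasing $u$ can only add to the terms it contains. So $F$ is non-decreasing in $u$. If $r'=r$, every edge of the variable $a_j$ that has a sign has sign $(-1)^{r_j}$. Hence $F$ is unate.

Now let $r,r'$ be independent. Fix the terms. The total measure of the cells with a given owner and direction has mean $\gamma/(2m)$ and variance at most $2^{-w}\gamma/(2m)$. By Chebyshev's inequality, all $2m$ of these totals are at least $\gamma/(4m)$, except with probability $16m^22^{-w}/\gamma=o(1)$. Also, with probability $1-o(1)$, the strings $r$ and $r'$ differ in at least $m/3$ coordinates.

Let $G$ be unate, and let $j$ be one of these coordinates. For one of the two owners, the cells of direction $j$ have the orientation that $G$ forbids in $a_j$. On every $a_j$-edge whose first component $u$ is in such a cell, $G$ differs from $F$ at one or both endpoints. Since the cells are disjoint, the distance between $F$ and $G$ is at least $\frac m3\cdot\frac\gamma{4m}\cdot\frac12=\gamma/24\ge\eps$.
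\end{proof}

\subsection{Non-adaptive lower bound for testing unateness}

\begin{theorem}\label{thm:lower}
Let $R\ge1$ and $n^{-1/2}\le\eps\le\eps_0$. Every non-adaptive tester for unateness of functions $f:\zo^n\to\{0,\dots,R\}$ makes $\Omega(q^*/\sqrt{\log n})$ queries, even with two-sided error.
\end{theorem}
\begin{proof}
Take a non-adaptive tester with $q$ queries. Since $q^*\le n^{3/2}$, we may assume $q\le n^2$. Put
$$k=\lfloor20q\,\nu(B)\rfloor,\qquad\ell=320\,b\ln n.$$
We build a protocol for sampled equality with parameters $m$ and $k$.

{\bf Public coins.}
The players jointly sample the tester's coins, the set $C$, the shift $z$, the terms and the owners. This fixes all $q$ queries and the cell, if any, in which each one lies. Call the outcome \emph{typical} if at most $k$ queries lie in $B$, and any two queries in the same cell are at Hamming distance at most~$\ell$.

Because $z$ is uniform, each query lies in $B$ with probability $\nu(B)$. So the first condition fails with probability at most $1/20$. For the second, take two queries at distance $d>\ell$. By Hoeffding's inequality for sampling without replacement, they differ in at least $d/4$ coordinates of $C$, except with probability $e^{-d/8}\le n^{-40}$. If they do, then by Claim~\ref{clm:cells} they share a cell with probability at most $30e^{-d/(64b)}\le30n^{-5}$. There are at most $n^4$ pairs. Hence the outcome is typical with probability at least $19/20-o(1)$.

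{\bf The protocol.}
Fix a typical outcome. At most $k$ cells contain a query. Bob uses his indices $j_1,j_2,\dots$ as the directions of those among them that he owns. His input bits then give him $\xi_c$ for each of these cells, so he can answer the queries in them. The answers to queries outside all cells are determined by the public coins.

For each of her cells $c$ that contains a query, Alice privately picks $j_c$. She sends the message of Claim~\ref{clm:cheap} for the set of strings $x_{[n]\setminus C}$, where $x$ ranges over the queries in~$c$. Bob now knows all the answers and outputs the tester's decision. Given the public coins, these answers have exactly the distribution they have for the random function $f$, both when $r'=r$ and when $r'$ is independent of~$r$.

{\bf The cost.}
Suppose that Alice's cell $c$ contains $q_c\ge1$ queries. Each is within distance $\ell$ of the first, so together they vary on at most $(q_c-1)\ell$ coordinates. By Claim~\ref{clm:cheap}, the message for $c$ reveals at most $q_c\ell/m$ bits about~$r$. The messages for different cells are independent given $r$, so their information is subadditive. The whole message $M$ therefore has $I(r;M)\le k\ell/m$. By Theorem~\ref{thm:oneway}, the advantage is at most $k\sqrt\ell/m$.

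On the other hand, by Lemma~\ref{lem:far} the tester's acceptance probabilities in the two cases differ by at least $1/3-o(1)$. Atypical outcomes account for at most $1/20+o(1)$ of this difference. Hence $k\sqrt\ell/m\ge1/4$. Since $k=O(\eps q)$ and $b=O(1+\eps\sqrt n/R)$, we conclude that
$$q=\Omega\Big(\frac n{\eps\sqrt{b\log n}}\Big)=\Omega\Big(\frac{q^*}{\sqrt{\log n}}\Big).$$
\end{proof}

Smaller values of $\eps$ follow by padding.

\begin{corollary}
The bound of Theorem~\ref{thm:lower} also holds for $2^{-n/3}\le\eps<n^{-1/2}$.
\end{corollary}
\begin{proof}
Let $n'=\lfloor n/2\rfloor$, and choose an integer $d\ge0$ such that $\eps'=2^d\eps$ lies in $[1/\sqrt{n'},2/\sqrt{n'})$. Then $d\le n/2$. Given a function $f'$ on $n'$ variables, pick a uniform $y^*\in\zo^d$. Define $f(x,y)=f'(x)$ if the first $d$ bits of $y\in\zo^{n-n'}$ equal $y^*$, and $f(x,y)=0$ otherwise.

If $f'$ is unate, then so is $f$. If $f'$ is $\eps'$-far from unate, then $f$ is $\eps$-far, because restrictions of unate functions are unate. Simulating a non-adaptive $q$-query tester on $f$ takes $q2^{-d}$ queries to $f'$ in expectation. Stop at 100 times this number, and take the majority of a constant number of runs. This gives a non-adaptive tester for $f'$ with $O(q2^{-d})$ queries. By Theorem~\ref{thm:lower}, $q2^{-d}=\Omega(n/(\eps'\sqrt{\log n}))$. Since $2^d\ge1$ and $\eps'=2^d\eps$, keeping track of the padding factor gives
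$$q=\Omega\Big(\frac{2^d\,n}{\eps'\sqrt{\log n}}\Big)=\Omega\Big(\frac n{\eps\sqrt{\log n}}\Big).$$
\end{proof}

\section{Conclusion and future work}

Three questions remain.
\begin{itemize}
\item For Boolean functions and constant $\eps$, one round of queries costs $\tTh(n^{3/4})$ and unlimited rounds cost $\tTh(n^{2/3})$. What do two or three rounds cost? Our reduction does not extend to them, because it needs the queries to be independent of the set $C$ and of the terms.
\item For Boolean functions and $\eps$ polynomially inside the range $(n^{-1/2},n^{-1/6})$, Theorem~\ref{thm:upper} improves even on the adaptive bounds $\tO(n^{2/3}/\eps^2)$ and $O(n/\eps)$ of~\cite{cw,bcprs}. We do not know the optimal dependence on $\eps$ for adaptive testers.
\item Theorems~\ref{thm:upper} and~\ref{thm:lower} differ by a factor of $\log^{11/2}n$. Is some power of $\log n$ necessary, as it is for real-valued functions?
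\end{itemize}

\end{document}
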